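\documentclass[11pt]{article}

\usepackage{amssymb,amsfonts,amsmath,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\newenvironment{proof}{\trivlist\item[\hskip\labelsep\mbox{\it Proof:}]}
{\hfill\mbox{$\square$}\endtrivlist}
\newenvironment{algo}[1]{\par\bigskip\noindent\hrulefill\par\noindent
\textbf{Algorithm} \texttt{#1}\par\medskip\noindent\ignorespaces}
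{\par\noindent\hrulefill\par\bigskip}

\title{Elimination by integration: periods of sparse polynomials in time polynomial in the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a probabilistic algorithm that computes any prescribed coefficient of the $k$-th power of a Laurent polynomial, as well as a Picard--Fuchs equation for its period, in time polynomial in $k$, the input size and the normalized volume of the Newton polytope. The number of variables is part of the input and no genericity is assumed. For polynomials given by straight-line programs, the volume can be replaced by a number of critical points. This is the counterpart, for integration, of elimination in time polynomial in the geometric degree. The role of Newton--Hensel lifting is played by an isomonodromic deformation.
\end{abstract}

\section{Introduction}

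Let $g\in\Z[X_1^{\pm1},\dots,X_n^{\pm1}]$ be a Laurent polynomial with support $\cS\subset\Z^n$, and let $\CT$ denote the constant term. The \emph{period} of $g$ is the series
$$\Pi_g(t)=\frac1{(2\pi\sqrt{-1})^n}\oint\frac1{1-tg}\,\frac{dX_1}{X_1}\cdots\frac{dX_n}{X_n}=\sum_{k\ge0}\CT(g^k)\,t^k .$$
Integration eliminates the variables $X_i$, as a projection does, and what corresponds to an eliminating polynomial is a linear differential equation for $\Pi_g$, called a Picard--Fuchs equation. We study the problem of computing such an equation, and individual coefficients of the powers $g^k$, at a cost governed by the normalized volume $\Vol(\cS)$ of the convex hull of $\cS$.

In algebraic elimination, this volume bounds the number of isolated roots in the torus of a system supported on $\cS$ (\cite{Kus76}), and two kinds of algorithms are available. Those of the first kind use resultant matrices (see, for instance, \cite{CE00}). These matrices are indexed by lattice points in a sum of $n+1$ polytopes, and the bounds for their size contain a factor exponential in $n$ besides the volume. Those of the second kind work with the solutions themselves and follow them along curves. Their cost is polynomial in the length of a straight-line program for the input and in geometric degrees (\cite{GHMMP98}, \cite{GLS01}). For sparse systems they rely on polyhedral deformations (\cite{HS95}, \cite{JMSW09}). In this way Herrero, Jeronimo and Sabia \cite{HJS14}, whose work is our starting point, compute projections of generic sparse varieties within a complexity polynomial in combinatorial invariants of the supports.

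For integration, the known general algorithms resemble the first kind. They use creative telescoping (\cite{Chy00}), reduction of the pole order (\cite{BLS13}, \cite{Lai16}) or, for $A$-hypergeometric systems, Gr\"obner bases and Macaulay type matrices (\cite{HNT17}, \cite{OT15}). Bostan, Lairez and Salvy \cite{BLS13} obtain the complexity $d^{O(n)}$ for an input of degree $d$. One can also reconstruct the equation from sufficiently many terms of the period (\cite{Met12}), but these terms are expensive: $g^k$ may have $\binom{k+n}{n}$ monomials even if $\Vol(\cS)=1$. Lairez \cite[Introduction]{Lai16} points out the lack of a direct method giving $k$ terms of a diagonal in $n$ variables with fewer than $k^n$ operations. To our knowledge, no algorithm polynomial in both $n$ and the volume was known for either task.

Here we obtain an integration algorithm of the second kind. Its main consequence is:

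\begin{theorem}\label{thm:sparse}
Let $g\in\Z[X_1^{\pm1},\dots,X_n^{\pm1}]$ be given by the list of its terms, with exponents and coefficients in binary, and let $\cD$ be the normalized volume of its Newton polytope. There are probabilistic algorithms that compute
\begin{enumerate}[(a)]
\item the coefficient of $X^\gamma$ in $g^k$, for given $k\ge1$ and $\gamma\in\Z^n$, within a number of bit operations polynomial in the input size, $k$ and $\cD$;
\item a non-zero operator in $\Z[t]\langle t\frac d{dt}\rangle$ that annihilates $\Pi_g$, of order at most $\cD+1$ and degree at most $\cD^2+\cD$, within a number of bit operations polynomial in the input size and $\cD$.
\end{enumerate}
\end{theorem}

The polynomials bounding the cost do not depend on $n$, and $g$ may be degenerate with respect to its Newton polytope.

Theorem \ref{thm:sparse} is a special case of a result in which the volume is replaced by a geometric degree. Let $f$ be any Laurent polynomial, and let $\cA$ be a set of $N$ points generating $\Z^n$ as a semigroup, for instance the canonical basis together with $(-1,\dots,-1)$. With new indeterminates $C=(C_a)_{a\in\cA}$, put
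\begin{equation}\label{eq:F}
F=f+\sum_{a\in\cA}C_aX^a .
\end{equation}
Let $\delta_j$ be the number of critical points in the torus of $F$ as a function of $X_1,\dots,X_j$, for generic values of $C$ and $X_{j+1},\dots,X_n$.

\begin{theorem}\label{thm:main}
Let $f\in\Z[X_1^{\pm1},\dots,X_n^{\pm1}]$ be given by a division-free straight-line program of length $L$ in the $X_i$ and $X_i^{-1}$, and let $g=f+\sum_{a\in\cA}c_aX^a$ with $c\in\Z^N$ (for instance, $g=f$). Suppose we are given a bound $\delta$ for $\delta_1,\dots,\delta_n$, a bound $d$ for the absolute values of the exponents in $F$, and a bound $2^H$ for the $\ell^1$-norms of $f$ and $c$. There is a probabilistic algorithm that computes $\CT(g^k)$, and a non-zero operator of order at most $\delta+1$ and degree at most $\delta^2+\delta$ annihilating $\Pi_g$, within a number of bit operations polynomial in $L,N,d,H,k$ and $\delta$.
\end{theorem}

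The number $\delta$ may be exponentially smaller than the volume (see Section \ref{sec:examples}). We also deduce that integer feasibility problems in standard form can be decided in probabilistic time polynomial in the volume spanned by their columns (Corollary \ref{cor:app}).

Our algorithm integrates one variable at a time. After $j$ steps it keeps the critical points of a single $j$-dimensional slice and finitely many constant terms on that slice. The main point (Proposition \ref{prop:rigid}) is that these data determine their own derivative with respect to $X_{j+1}$, through a linear system of polynomial size. They can therefore be expanded in $X_{j+1}$ to any order without repeating the previous steps, so the costs of the $n$ steps add up instead of multiplying.

The principle that the motion of the singularities determines an isomonodromic family is classical (see \cite{JMU81}). It underlies the reconstruction of Frobenius manifolds from one point (\cite{Dub96}), which Douai and Sabbah \cite{DS03} applied to Laurent polynomials. Our contribution is an effective form of this principle and its use for elimination. The one deep result we rely on is Sabbah's theorem on Brieskorn lattices of tame functions (\cite{Sab06}). Induction on slices has been used for the numerical computation of periods in \cite{LPV24}, and passing through a generic deformation to treat degenerate inputs appears in \cite{BLS13}. We have not optimized the exponents in our bounds, and we do not claim that the operator obtained has minimal order.

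Section \ref{sec:prelim} fixes the notation and the computational model. Section \ref{sec:theory} contains the results on which the algorithm is based. The algorithm, some examples and the applications are given in Section \ref{sec:algorithms}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notation}

For a finite set $\cS\subset\Z^n$, $\Vol(\cS)$ is the volume of $\conv(\cS)$ inside its affine span, normalized so that a unimodular lattice simplex has volume $1$. It is a positive integer, and $\Vol(\cS')\le\Vol(\cS)$ if $\emptyset\ne\cS'\subset\cS$. It can be computed in time polynomial in its value and the size of $\cS$, because a triangulation built by placing the points one after another never has more than $\Vol(\cS)$ maximal simplices. A finite set generates $\Z^n$ as a semigroup if and only if it generates it as a group and its convex hull has $0$ as an interior point.

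We keep the notation of (\ref{eq:F}) and Theorem \ref{thm:main}; note that $n<N$. For $0\le j\le n$ we set
$$K_j=\Q(C,X_{j+1},\dots,X_n),$$
and we write $\CT_j$ for the constant term with respect to $X_1,\dots,X_j$. We put $\theta_i=X_i\,\partial/\partial X_i$, $F_i=\theta_iF$, $F_{il}=\theta_i\theta_lF$ and $F_{ilm}=\theta_i\theta_l\theta_mF$.

\subsection{Algorithms and codification}\label{sec:model}

A \emph{straight-line program} (slp) with inputs $y_1,\dots,y_s$ in a field is a sequence of instructions, each of which produces $1$, an input, or the sum, difference, product or quotient of two earlier results. No division by zero may occur. Other constants are not allowed.

Our algorithm handles elements of $\Q(C,X)$ encoded by slp's with inputs $C,X$. By carrying numerators and denominators separately, an slp of length $S$ expresses its results as quotients of integer polynomials whose degrees and coefficient bit lengths are $2^{O(S)}$. Such a polynomial, if non-zero, remains non-zero with high probability at a random point modulo a random prime of $O(S)$ or more bits (\cite{IM83}). Hence zero tests take probabilistic polynomial time, with exponentially small error probability. Once the outcomes of its zero tests are known, Gaussian elimination is an slp in the entries of the matrix. In this sense, each of our subroutines constructs an slp in its inputs.

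We need two elementary facts.

\begin{lemma}\label{lem:taylor}
Let $K'$ be a field of characteristic zero, $K=K'(x)$, and let $y\in K^s$ have $x$ among its coordinates. Suppose that an slp of length $S$ with inputs $y$ computes $\partial y/\partial x$ and a Laurent polynomial $p\in K'[x^{\pm1}]$ with exponents in $[-e,e]$. Then we can construct an slp with inputs $y$, of length polynomial in $S,s,e$, that computes the constant term of $p$.
\end{lemma}

\begin{proof}
Let $\tau:K\to K[[T]]$ be the $K'$-algebra morphism with $\tau(x)=x+T$. It maps non-zero elements to units, so the given slp can be executed in $K[T]/(T^i)$ on the inputs $\tau(y)$, for any $i\ge1$. This produces $\tau(\partial y/\partial x)=\frac d{dT}\tau(y)$ modulo $T^i$, and hence $\tau(y)$ modulo $T^{i+1}$. Starting from $\tau(y)\equiv y\pmod T$, we obtain $\tau(y)$ and $\tau(p)$ modulo $T^{2e+1}$. Now $(x+T)^e\tau(p)$ is a polynomial in $T$ of degree at most $2e$. After the substitution $T=Y-x$, its coefficient of $Y^e$ is the constant term of $p$.
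\end{proof}

\begin{lemma}\label{lem:eval}
Suppose an slp of length $S$ with inputs $C,X$ computes $P\in\Z[C]$, of degree at most $k$. Given $c\in\Z^N$ and a bound $|P(c)|\le2^{H'}$, the integer $P(c)$ can be computed in probabilistic time polynomial in $S,k,H'$ and the size of $c$.
\end{lemma}

\begin{proof}
We use Strassen's elimination of divisions (\cite{Str73}). Choose a random prime $p>2^{H'+1}$ of polynomial bit length and a random point $(c^*,x^*)$ over $\mathbb F_p$. With high probability, no numerator or denominator of a divisor occurring in the slp vanishes at this point. Then the slp can be executed in $\mathbb F_p[T]/(T^{k+1})$ on $C=c^*+T(c-c^*)$, $X=x^*$. It returns the polynomial $P(c^*+T(c-c^*))$, and we set $T=1$.
\end{proof}

\section{Theoretical results}\label{sec:theory}

\subsection{From the volume to critical points}\label{sec:reduction}

We first show that Theorem \ref{thm:main}, with $f=0$, implies Theorem \ref{thm:sparse}.

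\begin{lemma}\label{lem:volume}
Let $f=0$. After a unimodular change of coordinates, computable in polynomial time, one can take $d=n\Vol(\cA)$ and $\delta=\Vol(\cA)$.
\end{lemma}

\begin{proof}
Choose linearly independent $a_1,\dots,a_n\in\cA$. By the Hermite normal form, we may assume that the matrix $A$ with these columns is lower triangular, with entries of absolute value at most $|\det A|$. Since $0\in\conv(\cA)$, the determinant of any $n$ points of $\cA$ has absolute value at most $\Vol(\cA)$. By Cramer's rule, the entries of $A^{-1}a$ are bounded by $\Vol(\cA)/|\det A|$ for $a\in\cA$. This gives the value of $d$.

Let $P_j$ be the projection of $\conv(\cA)$ to the first $j$ coordinates. By Kushnirenko's theorem, $\delta_j\le j!\operatorname{vol}_j(P_j)$. The length of the fibers of $P_{j+1}\to P_j$ is a concave non-negative function on $P_j$. It is at least $1$ at the origin, because this fiber contains $0$ and the image of $a_{j+1}$. Therefore $\operatorname{vol}_{j+1}(P_{j+1})\ge\operatorname{vol}_j(P_j)/(j+1)$, and so $\delta_j\le n!\operatorname{vol}_n(P_n)=\Vol(\cA)$.
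\end{proof}

Let $g$ have support $\cS$ and let $\cD=\Vol(\cS)$. If $0\notin\conv(\cS)$, then $\Pi_g=1$. Otherwise, let $\cA$ be the set of points of $\cS$ on the smallest face of $\conv(\cS)$ containing $0$. Only the terms with exponents in $\cA$ contribute to $\Pi_g$, and the case $\cA=\{0\}$ is trivial. In a basis of the lattice $\Z\cA$, the set $\cA$ generates the lattice as a semigroup and has volume at most $\cD$. So Theorem \ref{thm:main} and Lemma \ref{lem:volume} give part (b) of Theorem \ref{thm:sparse}, and part (a) for $\gamma=0$.

For general $\gamma$, we may assume that $\gamma\in k\conv(\cS)$, as the coefficient is zero otherwise. Let $\hat g=X_0\,g+X_0^{-k}X^{-\gamma}$. The exponent of $X_0$ shows that $\CT(\hat g^{\,k+1})$ is $k+1$ times the coefficient of $X^\gamma$ in $g^k$. The Newton polytope of $\hat g$ is a pyramid of lattice height $k+1$ over $\conv(\cS)$, so its normalized volume is $(k+1)\cD$. This gives part (a).

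\subsection{The critical points of a slice}

For the rest of Section \ref{sec:theory} we fix $1\le j\le n$ and write
$$K=K_j,\qquad R=K[X_1^{\pm1},\dots,X_j^{\pm1}],\qquad J=R/(F_1,\dots,F_j),\qquad \mu=\delta_j .$$
The class of $r\in R$ in $J$ is denoted by $\overline r$, and $u=\overline F$. A derivation of $K$ acts on $R$ through the coefficients.

\begin{lemma}\label{lem:J}
The ring $J$ is a field of degree $\mu\ge1$ over $K$, it is generated by $u$, and the matrix $(\overline F_{il})_{i,l\le j}$ is invertible. The unique extension to $J$ of a derivation $\vartheta$ of $K$ satisfies
\begin{equation}\label{eq:implicit}
\vartheta u=\overline{\vartheta F},\qquad \sum_{l\le j}\overline F_{il}\,\frac{\vartheta\overline X_l}{\overline X_l}=-\overline{\vartheta F_i}\quad(1\le i\le j).
\end{equation}
\end{lemma}

\begin{proof}
The first $j$ coordinates of the points of $\cA$ form a matrix of rank $j$. Thus the equations $F_1=\dots=F_j=0$ can be solved for $j$ of the $C_a$, and $\Q[C,X^{\pm1}]/(F_1,\dots,F_j)$ is a domain of dimension $N+n-j$. This is the transcendence degree of $K$.

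Choose real $c_a>0$ with $\sum c_aa=0$. Then $\sum c_aX^a$ has a critical point at $(1,\dots,1)$, with positive definite Hessian. By the implicit function theorem applied to $F/\lambda$, for large $\lambda$ the equations have a solution whenever $C/\lambda$ is near $c$ and $X_{j+1},\dots,X_n$ are near $1$. Hence the generic fiber is non-empty, and $J$ is a finite field extension of $K$. It is separable, so its degree is $\mu$ and the Hessian is invertible.

For $r\in R$, the chain rule gives $\vartheta\overline r=\overline{\vartheta r}+\sum_l\overline{\theta_lr}\;\vartheta\overline X_l/\overline X_l$, which implies (\ref{eq:implicit}). In particular, $\partial u/\partial C_a=\overline{X^a}$. The field $K(u)$ is stable under these derivations and the $X^a$ generate the $K$-algebra $R$, so $K(u)=J$.
\end{proof}

The \emph{geometric resolution} of $J$ is the family $(q,v_1,\dots,v_j)$ in $K[Y]$, where $q$ is the minimal polynomial of $u$, $\overline X_i=v_i(u)$ and $\deg v_i<\mu$.

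\subsection{The Brieskorn lattice}

Let $z$ be a new variable and $h=1/z$. Integrands $r\,e^{zF}$ modulo integration by parts form the $K[z,h]$-module
$$G=R[z,h]\Big/\sum_{i\le j}(\theta_i+zF_i)\,R[z,h].$$
We write $[r]$ for the class of $r$. The \emph{Brieskorn lattice} $G_0\subset G$ is the image of $R[h]$. For a derivation $\vartheta$ of $K$, the operators
$$\partial=\frac{\partial}{\partial z}+F\qquad\hbox{and}\qquad\nabla_\vartheta=\vartheta+z\,\vartheta F$$
commute with each other and with the $\theta_i+zF_i$, so they act on $G$. We have $\partial(z^mG_0)\subset z^mG_0$ for every $m\in\Z$. Put $\omega=[1]$ and $\omega_l=\partial^l\omega=[F^l]$. The map
$$\Lambda:G\to K((z)),\qquad\Lambda[r]=\CT_j(r\,e^{zF}),$$
is well defined and $K[z,h]$-linear, and it transforms $\partial$ into $d/dz$. We set
$$\Phi=\Lambda\omega=\sum_{i\ge0}\CT_j(F^i)\,z^i/i! .$$

An embedding $K\subset\C$ turns $F$ into a function on $U=(\C^*)^j$. Such a function is \emph{cohomologically tame} if there are an open embedding $\iota:U\to\widetilde U$ in a quasi-projective variety and a proper extension $\widetilde F:\widetilde U\to\C$ of $F$ such that, for every $\lambda\in\C$, the vanishing cycles of $R\iota_*\Q_U$ with respect to $\widetilde F-\lambda$ are supported on finitely many points of $U$.

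\begin{lemma}\label{lem:tame}
There is an embedding $K\subset\C$ for which $F$ is cohomologically tame. For this embedding, $F$ is a locally trivial fibration over the complement of its critical values.
\end{lemma}

\begin{proof}
Give algebraically independent values to $X_{j+1},\dots,X_n$. The functions $y_0=f$ and $y_a=X^a$ define a closed embedding of $U$ in $\C^{N+1}$. Let $\overline U$ be its projective closure and $y_\infty$ the homogenizing coordinate. Fix an algebraic Whitney stratification of $\overline U$ having $U$ as a stratum. By Bertini's theorem, we can give the $C_a$ values, algebraically independent over $\Q(X_{j+1},\dots,X_n)$, such that the hyperplane defined by $\ell=y_0+\sum C_ay_a$ is transversal to every stratum $S\subset\{y_\infty=0\}$.

Let $\widetilde U=\{(y,\lambda)\in\overline U\times\C:\ell(y)=\lambda y_\infty\}$ and $\widetilde F(y,\lambda)=\lambda$. The variety $\widetilde U$ is the intersection of $\overline U\times\C$ with a smooth hypersurface transversal to its strata. So it is Whitney stratified by the graph of $F$ and the sets $(S\cap\{\ell=0\})\times\C$. The map $\widetilde F$ is proper, and it is a submersion on every stratum except at the $\mu$ critical points of $F$. The claims follow from \cite[Proposition 4.2.8]{Dim04} and Thom's first isotopy lemma.
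\end{proof}

We fix this embedding and indicate extension of scalars to $\C$ by a subscript. The following is due to Sabbah \cite[\S1, \S10 and Corollary 13.2]{Sab06}, applied to the function $-F$; see also the summary in \cite{Sab18}.

\begin{theorem}[Sabbah]\label{thm:sabbah}
If $F$ is cohomologically tame, then:
\begin{enumerate}[(a)]
\item $G_{0,\C}$ is a free $\C[h]$-module of rank $\mu$.
\item $G_\C$ has a regular singularity at $z=0$. It has an increasing exhaustive filtration $(V_\alpha)_{\alpha\in\Q}$ by free $\C[z]$-modules of rank $\mu$, with a discrete set of jumps, such that $zV_\alpha=V_{\alpha-1}$, $\partial V_\alpha\subset V_{\alpha+1}$, and $z\partial+\alpha$ is nilpotent on $V_\alpha/V_{<\alpha}$.
\item The jumps of the filtration induced on $G_{0,\C}/hG_{0,\C}$ lie in $[0,j]$.
\end{enumerate}
\end{theorem}

For $f=0$, which is the case needed for Theorem \ref{thm:sparse}, this filtration is given by the Newton polytope (\cite[\S4]{DS03}).

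We draw three consequences. First, $G_0$ is free of rank $\mu$ over $K[h]$. Since $[F_ir]=-h[\theta_ir]$, there is a surjection $J\to G_0/hG_0$, which is bijective by dimension. It identifies $\partial$ with multiplication by $u$.

Second, a polynomial in $z\partial$ without negative roots acts bijectively on $V_\alpha/V_{<\alpha}$ for $\alpha>0$. Hence, for such a polynomial $P$ and $\eta\in G_\C$,
\begin{equation}\label{eq:test}
P(z\partial)\,\eta\in V_0\ \Longrightarrow\ \eta\in V_0 .
\end{equation}

Third, choose $e_i\in G_{0,\C}\cap V_{\alpha_i}$, for $1\le i\le\mu$, lifting a basis of $G_{0,\C}/hG_{0,\C}$ adapted to the filtration. By (c), $\alpha_i\ge0$. For $\alpha<0$ we have $G_{0,\C}\cap V_\alpha=h(G_{0,\C}\cap V_{\alpha-1})$. This space is then contained in $h^mG_{0,\C}$ for all $m$, so it is zero. By induction on $\lfloor\alpha\rfloor$, the space $G_{0,\C}\cap V_\alpha$ is spanned by the $h^me_i$ with $m\ge0$ and $m+\alpha_i\le\alpha$. Thus the $e_i$ form a basis of $G_{0,\C}$ and, for all integers $r,s$,
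\begin{equation}\label{eq:box}
z^rG_{0,\C}\cap V_s\ \subset\ \operatorname{span}_\C\{z^me_i:\ -s\le m\le r,\ 1\le i\le\mu\}.
\end{equation}

\begin{lemma}\label{lem:V0}
We have $\omega\in V_0$. Moreover, $\nabla_\vartheta V_m\subset V_m$ for every $m\in\Z$ and every derivation $\vartheta$ of $K$, extended in any way to $\C$.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_\mu$ be the critical values of $F$. By Lemma \ref{lem:J}, they are distinct and the critical points are nondegenerate. Choose $\zeta\in\C^*$ such that the numbers $\zeta u_i$ have distinct real parts and distinct imaginary parts. Let $\Gamma_i$ be the Lefschetz thimble over the half-line $u_i-\zeta^{-1}\R_{\ge0}$.

We may take $\Gamma_i$ to be a semialgebraic $j$-cycle on which $F$ is proper. Indeed, by Hardt's theorem (\cite[Chapter 9]{BCR98}), $F$ is semialgebraically trivial over the half-line beyond some point $u'$. Replace the part of the thimble over $[u_i,u']$ by a homologous compact semialgebraic relative cycle of the pair $(F^{-1}[u_i,u'],F^{-1}(u'))$, and prolong its boundary by means of the trivialization. Since semialgebraic functions have polynomial growth, the $|X_l|^{\pm1}$ are bounded on $\Gamma_i$ by a power of $2+|F|$.

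Expand $\Omega=\bigwedge_{l\le j}dX_l/X_l$ using $dX_l/X_l=d\log|X_l|+\sqrt{-1}\,d\arg X_l$. Up to a constant, each term is the pull-back of the invariant volume form by a semialgebraic map from $\Gamma_i$ to a product of circles and copies of $\R_{>0}$. The finite fibers of such a map have bounded cardinality. Therefore, the integral of $|\Omega|$ over $\Gamma_i\cap\{|F|\le T\}$ is $O(\log^jT)$.

It follows that, for $z\in\zeta\R_{>0}$, the integrals $I_i[r]=\int_{\Gamma_i}r\,e^{zF}\,\Omega$ converge, and that $I_i(\omega)=O(|\log z|^j)$ as $z\to0$. By Stokes' theorem, the $I_i$ are solutions of $G_\C$, that is, $\C[z,h]$-linear maps transforming $\partial$ into $d/dz$. They form a basis of solutions, because $I_i(\omega)$ is asymptotic to a non-zero multiple of $z^{-j/2}e^{zu_i}$ as $z\to\infty$. As the singularity at $0$ is regular, on an element of $V_\alpha\setminus V_{<\alpha}$ some solution has leading term $z^{-\alpha}$ times a non-zero polynomial in $\log z$. Hence $\omega\in V_0$.

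For the second statement, note that $V_0$ is finitely generated over $\C[z]$. By Leibniz's rule, $\nabla_\vartheta V_0\subset V_c$ for some integer $c\ge0$. Since $\nabla_\vartheta$ commutes with $z$, we get $\nabla_\vartheta V_{-c}\subset V_0$. The characteristic polynomial $P$ of $z\partial$ on $V_0/V_{-c}$ has non-negative rational roots, so $P(z\partial)$ commutes with $\nabla_\vartheta$. Then $P(z\partial)\nabla_\vartheta V_0\subset\nabla_\vartheta V_{-c}\subset V_0$, and (\ref{eq:test}) gives $\nabla_\vartheta V_0\subset V_0$. It remains to multiply by $z^{-m}$.
\end{proof}

In particular, $\omega_l\in G_0\cap V_l$. By (\ref{eq:box}), the coordinates of $\omega_l$ in the basis $(e_i)$ are polynomials in $h$ of degree at most $l$.

\subsection{Degree bounds}

The algorithm will know neither the $e_i$ nor the $V_\alpha$. It will represent an element $\eta\in G$ by a truncation of the series $\Lambda\eta$. This is justified by the following zero estimate, which is proved in the manner of Shidlovskii's lemma (\cite{Shi89}).

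\begin{lemma}\label{lem:zero}
Let $m\ge\mu$ be an integer. If $\eta\in z^mG_0\cap V_m$ is non-zero, then $\ord_z\Lambda\eta\le5\mu m$.
\end{lemma}

\begin{proof}
Let $\eta'=h^m\eta\in G_0\cap V_{2m}$, and let $W\subset K(z)\otimes G$ be the $K(z)$-span of the $\partial^i\eta'$, $i\ge0$. Then $W\cap G_0$ is a non-zero saturated $K[h]$-submodule of $G_0$, stable under $\partial$. Its image in $J=K[u]$ is a non-zero subspace stable under multiplication by $u$, hence it is the whole field $J$. So $\dim W=\mu$, and $\eta',\dots,\partial^{\mu-1}\eta'$ are linearly independent over $K(z)$.

By (\ref{eq:box}), the coordinates of these elements have degree at most $2m+\mu$ in $h$. Cramer's rule gives
$$p(h)\,\omega=\sum_{i<\mu}p_i(h)\,\partial^i\eta',\qquad p\ne0,\quad\deg p_i\le\mu(2m+\mu),$$
with $p,p_i\in\C[h]$. Apply $\Lambda$. The left-hand side has order at most $0$ in $z$, since $\Phi(0)=1$. Therefore $\ord_z\Lambda\eta'\le\mu(2m+\mu+1)$, and $\ord_z\Lambda\eta\le m+\mu(2m+\mu+1)\le5\mu m$.
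\end{proof}

From now on, let
$$B=2\delta^2+1,\qquad \cW=\operatorname{span}_K\{h^i\omega_l:\ 0\le i,l\le B\}\subset G_0\cap V_{2B}.$$

\begin{lemma}\label{lem:W}
The elements $e_i$ and $he_i$ lie in $\cW_\C$. Consequently, $[\vartheta F]\in\cW$ for every derivation $\vartheta$ of $K$.
\end{lemma}

\begin{proof}
Let $w\in\C[h]$ be the determinant of $\omega_0,\dots,\omega_{\mu-1}$ in the basis $(e_i)$. Then $\deg w\le\binom\mu2$, and $w(0)\ne0$ because $J=K[u]$. Put $G^{(s)}=\sum_{l\le s}\C[h]\,\omega_l$. The quotient $G_{0,\C}/G^{(\mu-1)}$ has dimension $\deg w$ and is killed by $w$. So $G^{(s)}=G^{(s+1)}$ for some $s$ with $\mu-1\le s\le\mu^2$, and this module is stable under $\partial$.

On the finite-dimensional space $G_{0,\C}/G^{(s)}$, the operator $h$ is invertible, and $\partial h-h\partial=-h^2$ implies $\partial h^{-1}-h^{-1}\partial=1$. Taking traces, we see that this space is zero.

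Thus $e_i=\sum_{l\le s}p_l(h)\,\omega_l$. Since $wG_{0,\C}\subset G^{(\mu-1)}$, we may assume that $\deg p_l\le\binom\mu2$ for $l\ge\mu$. Then $\sum_{l<\mu}p_l\omega_l$ has coordinates of degree at most $\binom\mu2+\mu^2$, and Cramer's rule gives $\deg p_l\le2\binom\mu2+\mu^2\le2\mu^2$ for $l<\mu$. This proves the first claim.

By Lemma \ref{lem:V0}, $[\vartheta F]=h\nabla_\vartheta\omega\in G_0\cap V_1$. By (\ref{eq:box}), it lies in $\cW_\C\cap G=\cW$.
\end{proof}

\begin{lemma}\label{lem:ode}
The least $r$ for which there is a non-trivial relation $\sum_{l\le r}p_l(h)\,\omega_l=0$, with $p_l\in K[h]$ of degree at most $B$, is $r=\mu$. Take such a relation in which the $p_l$ are not all divisible by $h$. Then:
\begin{enumerate}[(a)]
\item $\sum p_l(0)Y^l$ is a non-zero scalar multiple of $q$.
\item After multiplication on the left by a scalar and a power of $z$, the operator $\sum p_l(h)\partial^l$ takes the form
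$$\cL=b_0(z\partial)+z\cL_1,\qquad\cL_1\in K[z]\langle z\partial\rangle,$$
where $b_0$ is monic of degree $\mu$ and its roots are rational numbers in $[0,2B+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $\omega_0,\dots,\omega_{\mu-1}$ are independent over $K[h]$. Cramer's rule gives a relation with $r=\mu$ and degrees at most $\binom{\mu+1}2\le B$, first over $\C$ and therefore over $K$. Reduction modulo $h$ proves (a).

Since $z^l\partial^l$ is a polynomial of degree $l$ in $z\partial$, the operator can be brought to the stated form with $b_0$ monic of degree at most $\mu$. Let
$$\cN=\C[z]\langle z\partial\rangle\,\omega=\operatorname{span}_\C\{z^m\omega_l:\ m\ge l\ge0\}.$$
By Lemma \ref{lem:V0}, $\cN\subset V_0$. By (\ref{eq:box}) and Lemma \ref{lem:W}, $V_{-2B}\subset\cN$. Hence $\cN/z\cN$ has dimension $\mu$ and is a subquotient of $V_0/V_{-2B-1}$. The class of $\omega$ is a cyclic vector for $z\partial$ on $\cN/z\cN$, and $b_0(z\partial)$ kills it. So $b_0$ is the characteristic polynomial of $z\partial$ on this space, and (b) follows from Theorem \ref{thm:sabbah}(b).
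\end{proof}

\subsection{Rigidity}

The class of an element of $G_0$ modulo $h^2$ can be read off at the critical points, by the first two terms of the stationary phase expansion. Let $(F^{il})$ be the inverse of the matrix $(\overline F_{il})$. For $r\in R$, put
$$\Delta r=\frac12\sum_{i,l\le j}F^{il}\Big(\overline{\theta_i\theta_lr}-\sum_{m,s\le j}\overline F_{ilm}\,F^{ms}\,\overline{\theta_sr}\Big)\in J .$$

\begin{lemma}\label{lem:rho}
The formula $\rho[r]=\overline r-h\,\Delta r$, for $r\in R$, defines a $K[h]$-linear map $\rho:G_0\to J[h]/(h^2)$ with kernel $h^2G_0$. We have $\rho(\omega_l)=u^l-\frac j2\,l\,u^{l-1}h$.
\end{lemma}

\begin{proof}
Let $p\le j$. Modulo $(F_1,\dots,F_j)$ we have
$$\theta_s(rF_p)\equiv rF_{ps},\qquad\theta_i\theta_l(rF_p)\equiv(\theta_ir)F_{pl}+(\theta_lr)F_{pi}+rF_{ilp}.$$
The terms with third derivatives cancel in $\Delta(rF_p)$, which leaves $\Delta(rF_p)=\overline{\theta_pr}$. So the formula defines a surjection onto $J[h]/(h^2)$ from
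$$Q=R[h]\Big/\Big(h^2R[h]+\sum_{p\le j}(h\theta_p+F_p)R[h]\Big).$$
Since $Q/hQ=J$, we have $\dim_KQ\le2\mu$. The module $Q$ also maps onto $G_0/h^2G_0$. Both targets have dimension $2\mu$, so both maps are isomorphisms. The last formula follows from $\theta_s(F^l)\equiv0$ and $\theta_i\theta_s(F^l)\equiv lF^{l-1}F_{is}$.
\end{proof}

With $b_0$ as in Lemma \ref{lem:ode}, define
$$b(Y)=\prod_{m=0}^{2B-1}b_0(Y-m),\qquad M=2B\delta+1,$$
$$\cN'=\operatorname{span}_K\{z^m\omega_l:\ 0\le l\le B,\ l\le m\le M\}\subset V_0 .$$
The polynomial $b$ has rational coefficients, no negative roots, and degree less than $M$. We can now prove the result on which the algorithm rests.

\begin{proposition}\label{prop:rigid}
Let $\vartheta$ be a derivation of $K$. Then $[\vartheta F]$ is the only element $\eta\in\cW$ such that
\begin{equation}\label{eq:rigid}
\rho(\eta)=\overline{\vartheta F}-h\,\Delta(\vartheta F)\qquad\hbox{and}\qquad b(z\partial)(z\eta)\in\cN'.
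\end{equation}
\end{proposition}

\begin{proof}
The element $[\vartheta F]$ lies in $\cW$ by Lemma \ref{lem:W}, and it satisfies the first condition by definition. Let $\cN$ be as in the proof of Lemma \ref{lem:ode}. The operator $b_0(z\partial-m)$ maps $z^m\cN$ to $z^{m+1}\cN$, so $b(z\partial)\omega\in z^{2B}\cN\subset V_{-2B}$. As $b$ has rational coefficients, Lemma \ref{lem:V0} gives
$$b(z\partial)\big(z[\vartheta F]\big)=b(z\partial)\nabla_\vartheta\omega=\nabla_\vartheta\,b(z\partial)\omega\in V_{-2B}.$$
This element also lies in $z^MG_0$. By (\ref{eq:box}), it is a linear combination of the $z^me_i$ with $2B\le m\le M$. These belong to $\cN'_\C$ by Lemma \ref{lem:W}, so the second condition holds.

Conversely, let $\eta$ satisfy (\ref{eq:rigid}). By (\ref{eq:test}), the second condition implies $\eta\in V_1$. By Lemma \ref{lem:rho}, the first one then gives $\eta-[\vartheta F]\in h^2G_0\cap V_1$. This space is zero, by (\ref{eq:box}) with $r=-2$ and $s=1$.
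\end{proof}

\section{Algorithms}\label{sec:algorithms}

Let $\kappa=\max\{k,12B\delta^2\}$. At level $j$ we use two lists of elements of $K_j$:
\begin{itemize}
\item $\mathbf T_j$ consists of $\CT_j(F^i)$ and $\CT_j(X^aF^i)$, for $0\le i\le\kappa$ and $a\in\cA$;
\item $\mathbf S_j$ consists of $\CT_j(F^i)$, for $0\le i\le\kappa$, and the coefficients of the geometric resolution $(q,v_1,\dots,v_j)$.
\end{itemize}
Both lists also include $C,X_{j+1},\dots,X_n$. In Sections \ref{sec:sub} and \ref{sec:mainalg}, ``polynomial'' means polynomial in $L,N,d,\delta,k$.

\subsection{Subroutines}\label{sec:sub}

Since $\Lambda(z^m\omega_l)=z^m\Phi^{(l)}$, Lemma \ref{lem:zero} turns the search for linear relations in $G$ into linear algebra on coefficients of series. Relations among elements of $G_0\cap V_{2B}$ are decided by the coefficients up to $z^{10B\delta}$. For the generators of $\cW$, these only involve $\CT_j(F^i)$ with $i\le10B\delta+2B\le\kappa$. So $\mu$, $q$, $\cL$ and $b_0$ can be obtained from either list by Lemma \ref{lem:ode}. Moreover, $b_0(i)\ne0$ for $i>\kappa$. Thus $\cL\Phi=0$ is a recurrence that yields as many further coefficients of $\Phi$ as needed.

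The first subroutine recovers the critical points from the constant terms.

\begin{algo}{CriticalGeomRes}
INPUT: The list $\mathbf T_j$, with $j\ge1$.
\begin{enumerate}
\item Compute $\mu$ and $q$, and represent $J$ as $K_j[Y]/(q)$.
\item For each $a\in\cA$, find $p_{il}\in K_j$ such that $[X^a]=\sum_{i,l\le B}p_{il}h^i\omega_l$, by comparing the images under $\Lambda$ up to $z^{10B\delta}$. Then $\overline{X^a}=\sum_lp_{0l}u^l$.
\item Write the first $j$ vectors of the canonical basis as integer combinations of the points of $\cA$. Compute the corresponding products $\overline X_1,\dots,\overline X_j$ in $J$.
\end{enumerate}
OUTPUT: The list $\mathbf S_j$.
\end{algo}

The systems in Step 2 have solutions by Lemma \ref{lem:W}, because $X^a=\partial F/\partial C_a$. Every solution gives an identity in $G$, by Lemma \ref{lem:zero}. The integers in Step 3 can be found with polynomial bit length, and the powers are computed by repeated squaring. Hence the subroutine is correct and produces an slp of polynomial length.

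The second subroutine differentiates the data of a slice.

\begin{algo}{Derive}
INPUT: The list $\mathbf S_j$, with $1\le j<n$, and $\vartheta=\partial/\partial X_{j+1}$ or $\vartheta=\partial/\partial C_a$.
\begin{enumerate}
\item Compute $\cL$, $b$, and the coefficients of $\Phi$ up to $z^{\kappa+2B}$.
\item Compute $\overline{\vartheta F}$ and $\Delta(\vartheta F)$ in $J=K_j[Y]/(q)$.
\item Find a solution $(p_{il},p'_{ml})$ over $K_j$ of the linear system
\begin{align*}
\sum_{i,l\le B}p_{il}\,h^i\rho(\omega_l)&=\overline{\vartheta F}-h\,\Delta(\vartheta F)&&\hbox{in }J[h]/(h^2),\\
b\Big(z\frac d{dz}\Big)\sum_{i,l\le B}p_{il}\,z^{1-i}\Phi^{(l)}&\equiv\sum_{l\le B,\ l\le m\le M}p'_{ml}\,z^m\Phi^{(l)}&&\hbox{mod }z^{\kappa+1}.
\end{align*}
\item For $0\le s\le\kappa$, obtain $\CT_j(F^s\,\vartheta F)$ as $s!$ times the coefficient of $z^s$ in $\sum p_{il}z^{-i}\Phi^{(l)}$. Set $\vartheta\CT_j(F^s)=s\CT_j(F^{s-1}\vartheta F)$ for $s\ge1$, and $0$ for $s=0$.
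\item Compute $\vartheta u$ and the $\vartheta\overline X_i$ from (\ref{eq:implicit}). Obtain the coefficientwise derivatives $q^\vartheta$ and $v_i^\vartheta$, which have degree less than $\mu$, from
$$q^\vartheta(u)=-q'(u)\,\vartheta u,\qquad v_i^\vartheta(u)=\vartheta\overline X_i-v_i'(u)\,\vartheta u .$$
\end{enumerate}
OUTPUT: The list $\vartheta\mathbf S_j$ and the elements $\CT_j(F^s\,\vartheta F)$, for $0\le s\le\kappa$.
\end{algo}

Both sides of the congruence in Step 3 are images under $\Lambda$ of elements of $z^MG_0\cap V_M$, and $\kappa\ge5\delta M$. By Lemma \ref{lem:zero}, the congruence is equivalent to the equality of these elements. So the system expresses the conditions (\ref{eq:rigid}) for $\eta=\sum p_{il}h^i\omega_l$. By Proposition \ref{prop:rigid}, it has a solution, and every solution gives $\eta=[\vartheta F]$. This justifies Step 4. Step 5 is the result of differentiating $q(u)=0$ and $v_i(u)=\overline X_i$.

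All the linear systems have polynomial size. Steps 2 and 5 use $O(n^3)$ derivatives of $F$ of order at most three, each of which has an slp of polynomial length. Finally, for $\vartheta=\partial/\partial C_a$ the output contains the elements $\CT_j(X^aF^s)$. Running the subroutine for all $N+1$ derivations, we obtain:

\begin{lemma}\label{lem:derive}
For $1\le j<n$, Algorithm \emph{\texttt{Derive}} constructs an slp of polynomial length, whose only inputs are the entries of $\mathbf S_j$, that computes $\partial\mathbf S_j/\partial X_{j+1}$ and $\mathbf T_j$.
\end{lemma}

\subsection{An algorithm to find the constant terms}\label{sec:mainalg}

\begin{algo}{ConstantTerms}
INPUT: An slp for $f$, the set $\cA$ and the integers $d,\delta,k$.
\begin{enumerate}
\item Set $\mathbf S_0=(C,X_1,\dots,X_n)$.
\item For $j=0,\dots,n-1$:
\begin{enumerate}
\item Construct an slp with inputs $\mathbf S_j$ that computes $\partial\mathbf S_j/\partial X_{j+1}$ and $\mathbf T_j$. For $j=0$ use the slp for $F$, and for $j\ge1$ use \texttt{Derive}.
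\item Apply Lemma \ref{lem:taylor}, with $x=X_{j+1}$, $y=\mathbf S_j$ and $e=d(\kappa+1)$, to each $\CT_j(F^i)$ and $\CT_j(X^aF^i)$. This gives $\mathbf T_{j+1}$.
\item Apply \texttt{CriticalGeomRes} to $\mathbf T_{j+1}$. This gives $\mathbf S_{j+1}$.
\end{enumerate}
\end{enumerate}
OUTPUT: An slp with inputs $C,X$ that computes $\mathbf S_n$.
\end{algo}

\begin{theorem}\label{thm:slp}
Algorithm \emph{\texttt{ConstantTerms}} constructs, in probabilistic time polynomial in $L,N,d,\delta,k$, an slp for the polynomials $\CT(F^i)\in\Z[C]$, $0\le i\le k$, and for the geometric resolution of the critical points of $F$.
\end{theorem}

\begin{proof}
The elements to which Step 2(b) is applied are Laurent polynomials in $X_{j+1}$ over $K_{j+1}$, with exponents in $[-e,e]$. Correctness then follows by induction from Section \ref{sec:sub} and Lemma \ref{lem:taylor}.

Each pass through Step 2 produces an slp of polynomial length that computes $\mathbf S_{j+1}$ from $\mathbf S_j$. It uses the values of the entries of $\mathbf S_j$, but not the instructions that produced them. So the final slp is the concatenation of $n$ programs of polynomial length. Its construction requires a polynomial number of zero tests on slp's of polynomial length, which are carried out as in Section \ref{sec:model}.
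\end{proof}

\subsection{Examples}\label{sec:examples}

\noindent\textbf{One step of the algorithm.} Let $F=C_1X_1+C_2X_2+C_0/(X_1X_2)$ and $j=1$. Put $\alpha=C_0C_1/X_2$ and $\beta=C_2X_2$. Then $\Phi=e^{\beta z}\sum_i\alpha^iz^{2i}/(i!)^2$, and
$$\cL=(z\partial-\beta z)^2-4\alpha z^2,\qquad b_0=Y^2,\qquad q=(Y-\beta)^2-4\alpha,\qquad v_1=\frac{Y-\beta}{2C_1}.$$
For $\vartheta=\partial/\partial X_2$, the element characterized in Proposition \ref{prop:rigid} is $(3\beta\omega_0-\omega_1)/(2X_2)$. Writing $\varphi_i=\CT_1(F^i)$, Step 4 of \texttt{Derive} gives
$$2X_2\,\frac{\partial\varphi_i}{\partial X_2}=i\,(3\beta\varphi_{i-1}-\varphi_i).$$
This system determines the expansions of the $\varphi_i$ in $X_2$ from their values at one point. From the expansion of $\varphi_3=\beta^3+6\alpha\beta$, for instance, we get $\CT(F^3)=6C_0C_1C_2$.

\medskip

\noindent\textbf{Few critical points and large volume.} Let $\ell_s=\sum_i\ell_{si}X_i$, for $1\le s\le r$, be linear forms, let $P$ be a form of degree $n$ in $r$ variables, and let $f=P(\ell_1,\dots,\ell_r)/(X_1\cdots X_n)$. In general, the Newton polytope of $f$ has normalized volume $n^{n-1}$. Take $F=f+\sum C_iX_i+C_0/(X_1\cdots X_n)$, and put
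$$y_0=\frac{P(\ell)+C_0}{X_1\cdots X_n},\qquad y_s=\frac{(\partial_sP)(\ell)}{X_1\cdots X_n}\quad(1\le s\le r).$$
The equations $F_i=0$ read $X_i\,(C_i+\sum_s\ell_{si}y_s)=y_0$. They determine $C_1,\dots,C_j$ and leave $C_0$ and $X$ free, so $y_0\ne0$ in $J$. Hence they express $X_1,\dots,X_j$ in terms of $y_0,\dots,y_r$. Substituting in the definitions above gives $r+1$ equations of degree $O(n^2)$ in $r+1$ unknowns, and B\'ezout's inequality yields $\delta_j\le n^{O(r)}$.

If $P(\ell)=\prod_i\sum_lm_{il}X_l$, then $\CT(f)$ is the permanent of $(m_{il})$. So Theorem \ref{thm:main} contains a probabilistic version of Barvinok's theorem \cite{Bar96} that permanents of matrices of fixed rank can be computed in polynomial time.

\subsection{Computation for integer coefficients}

We now finish the proof of Theorem \ref{thm:main}. The integer $\CT(g^k)$ is the value at $c$ of $\CT(F^k)$, and its absolute value is at most $2^{k(H+1)}$. It is computed by Theorem \ref{thm:slp} and Lemma \ref{lem:eval}.

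For the differential equation, take $j=n$, $r=\delta+1$ and $E=\delta^2+\delta$, and write $\varphi_i=\CT(F^i)$. Consider the operators
$$P=\sum_{l\le E,\ i\le r}p_{li}\,t^l\Big(t\frac d{dt}\Big)^i,\qquad p_{li}\in\Q(C).$$
The coefficient of $t^\nu$ in $P\,\Pi_F$ is $\sum p_{li}(\nu-l)^i\varphi_{\nu-l}$, where $\varphi_s=0$ for $s<0$. For $\nu\ge E$, it equals $(\nu-E)!$ times the coefficient of $z^{\nu-E}$ in $\Lambda\eta_P$, where
$$\eta_P=\sum p_{li}\,\partial^{E-l}(z\partial)^i\omega\ \in\ z^rG_0\cap V_E .$$
By (\ref{eq:box}), the vanishing of $\eta_P$ and of the first $E$ coefficients of $P\,\Pi_F$ imposes at most $\delta(r+E+1)+E=\delta^3+3\delta^2+3\delta$ linear conditions. There are $(r+1)(E+1)=\delta^3+3\delta^2+3\delta+2$ unknowns. So some non-zero $P$ annihilates $\Pi_F$.

Let $\mathbf M_\infty(C)$ be the matrix of the infinite linear system $P\,\Pi_F=0$, and let $\mathbf M(C)$ consist of its rows with $\nu\le E+5\delta E$. By Lemma \ref{lem:zero} with $m=E$, the two matrices have the same kernel, hence the same rank.

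The entries of $\mathbf M(C)$ have degree $O(\delta^3)$. So, for a random $c'\in\Z^N$ of polynomial bit length, $\mathbf M(c')$ has this same rank with high probability. Put $c(T)=c+T(c'-c)$. Ranks cannot increase under specialization, so $\mathbf M(c(T))$ and $\mathbf M_\infty(c(T))$ both have that rank over $\Q(T)$. Therefore they have the same kernel, which is non-zero.

We compute the entries of $\mathbf M(c(T))$ in $\Z[T]$ by interpolation, using the first part of the proof. Linear algebra over $\Z[T]$ then gives, in polynomial time, a non-zero kernel vector with entries in $\Z[T]$ that are not all divisible by $T$. At $T=0$ it is a non-zero vector in the kernel of $\mathbf M_\infty(c)$, that is, an operator annihilating $\Pi_g$. This proves Theorem \ref{thm:main} and, by Section \ref{sec:reduction}, Theorem \ref{thm:sparse}.

\subsection{Applications}

\begin{corollary}\label{cor:app}
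Let $\cS\subset\Z^n$ be a set of $N$ points.
\begin{enumerate}[(a)]
\item The coefficient of $X^\gamma$ in $(\sum_{a\in\cS}C_aX^a)^k$, which is an $A$-hypergeometric polynomial in $C$, has a division-free slp with rational constants of length polynomial in $N$, $k$ and $\Vol(\cS)$.
\item If $g\in\Z[X]$ has support $\cS$ and $g(0)=0$, the first $k$ terms of the diagonal of $1/(1-g)$ can be computed in probabilistic time polynomial in the input size, $k$ and $\Vol(\cS)$.
\item Let $A$ be the matrix whose columns are the points of $\cS$, and let $\gamma\in\Z^n$ be given in binary. Whether $Ax=\gamma$ has a solution $x\in(\Z_{\ge0})^N$ can be decided in probabilistic time polynomial in the input size and $\Vol(\cS\cup\{0\})$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from Section \ref{sec:reduction}, Theorem \ref{thm:slp} and \cite{Str73}. For (b), the coefficient of $X^\gamma$ in $1/(1-g)$ is the sum of its coefficients in the powers $g^i$ with $i\le|\gamma|$.

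For (c) we use the proximity argument of \cite{CGST86}. Let $\cD=\Vol(\cS\cup\{0\})$. By Cramer's rule, the primitive integer vectors of minimal support in $\ker A$ have entries bounded by $\cD$. Use linear programming to find a rational solution $x^*\ge0$; if there is none, the answer is negative. Suppose that $x$ is a non-negative integer solution. Write $x-x^*=\sum\lambda_iy_i$, with $\lambda_i\ge0$ and at most $N$ such vectors $y_i$, all with signs compatible with those of $x-x^*$. Then $x'=x-\sum\lfloor\lambda_i\rfloor y_i$ is also a non-negative integer solution, and $\|x'-x^*\|_\infty\le N\cD$.

Put $l_i=\max\{0,\lceil x_i^*\rceil-N\cD\}$, so that $0\le x'_i-l_i\le2N\cD$. It follows that a solution exists if and only if $X^{\gamma-Al}$ has a non-zero coefficient in $(1+\sum_{a\in\cS}X^a)^{2N^2\cD}$. Theorem \ref{thm:sparse}(a) decides this.
\end{proof}

Finally, a positive power of $\cD$ appears to be unavoidable in Theorem \ref{thm:sparse}(a). For $g=\sum_{i,l\le s}m_{il}X_iY_l$ we have $\cD\le\binom{2s-2}{s-1}<4^s$, and the coefficient of $\prod_iX_iY_i$ in $g^s$ is $s!$ times the permanent of $(m_{il})$. A cost of $\cD^{o(1)}$ times a polynomial in $k$ and the input size would therefore contradict the randomized exponential time hypothesis, by \cite{DHMTW14}.

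\begin{thebibliography}{99}

\bibitem{Bar96} A. Barvinok. Two algorithmic results for the traveling salesman problem. Math. Oper. Res. 21 (1996), 65--84.

\bibitem{BCR98} J. Bochnak, M. Coste, M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{BLS13} A. Bostan, P. Lairez, B. Salvy. Creative telescoping for rational functions using the Griffiths--Dwork method. Proc. ISSAC 2013, 93--100.

\bibitem{CE00} J. Canny, I. Emiris. A subdivision-based algorithm for the sparse resultant. J. ACM 47 (2000), 417--451.

\bibitem{Chy00} F. Chyzak. An extension of Zeilberger's fast algorithm to general holonomic functions. Discrete Math. 217 (2000), 115--134.

\bibitem{CGST86} W. Cook, A. Gerards, A. Schrijver, \'E. Tardos. Sensitivity theorems in integer linear programming. Math. Programming 34 (1986), 251--264.

\bibitem{DHMTW14} H. Dell, T. Husfeldt, D. Marx, N. Taslaman, M. Wahl\'en. Exponential time complexity of the permanent and the Tutte polynomial. ACM Trans. Algorithms 10 (2014), Art. 21.

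\bibitem{Dim04} A. Dimca. \emph{Sheaves in Topology}. Springer, 2004.

\bibitem{DS03} A. Douai, C. Sabbah. Gauss--Manin systems, Brieskorn lattices and Frobenius structures (I). Ann. Inst. Fourier 53 (2003), 1055--1116.

\bibitem{Dub96} B. Dubrovin. Geometry of 2D topological field theories. In: Lecture Notes in Math. 1620, Springer, 1996, 120--348.

\bibitem{GHMMP98} M. Giusti, J. Heintz, J. E. Morais, J. Morgenstern, L. M. Pardo. Straight-line programs in geometric elimination theory. J. Pure Appl. Algebra 124 (1998), 101--146.

\bibitem{GLS01} M. Giusti, G. Lecerf, B. Salvy. A Gr\"obner free alternative for polynomial system solving. J. Complexity 17 (2001), 154--211.

\bibitem{HJS14} M. I. Herrero, G. Jeronimo, J. Sabia. Elimination for generic sparse polynomial systems. Discrete Comput. Geom. 51 (2014), 578--599.

\bibitem{HNT17} T. Hibi, K. Nishiyama, N. Takayama. Pfaffian systems of $A$-hypergeometric equations I: bases of twisted cohomology groups. Adv. Math. 306 (2017), 303--327.

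\bibitem{HS95} B. Huber, B. Sturmfels. A polyhedral method for solving sparse polynomial systems. Math. Comp. 64 (1995), 1541--1555.

\bibitem{IM83} O. Ibarra, S. Moran. Probabilistic algorithms for deciding equivalence of straight-line programs. J. ACM 30 (1983), 217--228.

\bibitem{JMSW09} G. Jeronimo, G. Matera, P. Solern\'o, A. Waissbein. Deformation techniques for sparse systems. Found. Comput. Math. 9 (2009), 1--50.

\bibitem{JMU81} M. Jimbo, T. Miwa, K. Ueno. Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I. Physica D 2 (1981), 306--352.

\bibitem{Kus76} A. G. Kushnirenko. Newton polytopes and the B\'ezout theorem. Funct. Anal. Appl. 10 (1976), 233--235.

\bibitem{Lai16} P. Lairez. Computing periods of rational integrals. Math. Comp. 85 (2016), 1719--1752.

\bibitem{LPV24} P. Lairez, E. Pichon-Pharabod, P. Vanhove. Effective homology and periods of complex projective hypersurfaces. Math. Comp. 93 (2024).

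\bibitem{Met12} P. Metelitsyn. How to compute the constant term of a power of a Laurent polynomial efficiently. arXiv:1211.3959.

\bibitem{OT15} K. Ohara, N. Takayama. Pfaffian systems of $A$-hypergeometric systems II: holonomic gradient method. Preprint, 2015.

\bibitem{Sab06} C. Sabbah. Hypergeometric periods for a tame polynomial. Port. Math. 63 (2006), 173--226. Numbering as in arXiv:math/9805077.

\bibitem{Sab18} C. Sabbah. Some properties and applications of Brieskorn lattices. arXiv:1804.00426.

\bibitem{Shi89} A. B. Shidlovskii. \emph{Transcendental Numbers}. De Gruyter, 1989.

\bibitem{Str73} V. Strassen. Vermeidung von Divisionen. J. Reine Angew. Math. 264 (1973), 184--202.

\end{thebibliography}

\end{document}
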